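\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,url}
\usepackage[margin=1.15in]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{eg}[equation]{Example}
\newtheorem{notation}[equation]{Notation}
\newtheorem{rem}[equation]{Remark}

\newcommand{\step}[2]{\par\medskip\noindent\emph{Step #1. #2}\ }
\newcommand{\real}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Rrank}{\mathop{\real\text{\upshape-rank}}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
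\newcommand{\wt}{\widetilde}

\begin{document}

\title{Normal subsemigroups of higher-rank lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Gamma$ be an irreducible lattice in a connected, semisimple, real Lie group $G$ with finite center and $\Rrank G\ge2$. We prove that every conjugation-invariant subsemigroup of $\Gamma$ is a subgroup. Equivalently, $\Gamma$ has no nontrivial bi-invariant partial order, and for each $\gamma\in\Gamma$ some product of conjugates of $\gamma$ is trivial. The lattice may be cocompact, and $G$ need not have Kazhdan's property~$(T)$. The proof converts an order into an increasing harmonic function on the symmetric space. It then applies the method of rank-one subgroups that Ghys, and later Witte and Zimmer, used for actions on the circle.
\end{abstract}

\maketitle

\section{Introduction}\label{intro}

G.~A.~Margulis proved that an irreducible lattice of higher real rank has only the obvious normal subgroups.

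\begin{defn}
Let $G$ be a connected, semisimple, real Lie group. We call a lattice $\Gamma\subset G$ \emph{irreducible} if its image in $G/N$ is dense whenever $N$ is a closed, connected, normal subgroup that is not compact.
\end{defn}

\begin{thm}[{Margulis \cite[Ch.~IV]{Margulis}, \cite[Thm.~17.1.1]{MorrisBook}}]\label{NST}
Let $\Gamma$ be an irreducible lattice in a connected, semisimple, real Lie group $G$ with finite center and no compact factors. If $\Rrank G\ge2$, then every infinite normal subgroup of $\Gamma$ has finite index.
\end{thm}

So if $\gamma\in\Gamma$ has infinite order, then the products of conjugates of $\gamma$ and $\gamma^{-1}$ fill a subgroup of finite index. This paper is about what happens when $\gamma^{-1}$ is not allowed.

\begin{defn}
Let $\Lambda$ be a group.
\begin{itemize}
\item A \emph{normal subsemigroup} of $\Lambda$ is a nonempty subset that is closed under multiplication and under conjugation by elements of $\Lambda$.
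\item A partial order on $\Lambda$ is \emph{bi-invariant} if $x\le y$ implies $axb\le ayb$ for all $a,b\in\Lambda$. It is \emph{trivial} if no two distinct elements are comparable.
\end{itemize}
\end{defn}

A group has a nontrivial bi-invariant partial order exactly when one of its normal subsemigroups fails to be a subgroup (see~\ref{equiv}). Whether this can happen in a higher-rank lattice is one of the orderability problems for arithmetic groups in the survey of D.~Witte Morris \cite{MorrisSurvey}. The corresponding problem for left-invariant \emph{total} orders was solved by B.~Deroin and S.~Hurtado \cite{DH}. We solve the problem for bi-invariant \emph{partial} orders.

\begin{thm}\label{main}
Let
\begin{itemize}
\item $G$ be a connected, semisimple, real Lie group, such that
\begin{itemize}
\item $G$ has finite center and no compact factors, and
\item $\Rrank G\ge2$; and
\end{itemize}
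\item $\Gamma$ be an irreducible lattice in $G$.
\end{itemize}
Then every normal subsemigroup of $\Gamma$ is a subgroup. Equivalently, every bi-invariant partial order on $\Gamma$ is trivial.
\end{thm}

Together with Theorem~\ref{NST}, this has the following consequence.

\begin{cor}
For each $\gamma\in\Gamma$ there are $n\ge1$ and $a_1,\dots,a_n\in\Gamma$ with
\[(a_1\gamma a_1^{-1})(a_2\gamma a_2^{-1})\cdots(a_n\gamma a_n^{-1})=e.\]
If $\gamma$ has infinite order, then the products of conjugates of $\gamma$ form a normal subgroup of finite index.
\end{cor}

The assumptions on the rank and on the center are both necessary.

\begin{eg}\label{examples}\leavevmode
\begin{enumerate}
\item\label{eg-qm} Suppose $q\colon\Lambda\to\real$ is a nonzero homogeneous quasimorphism with defect $\Delta$. Then $\{\,g\mid q(g)>\Delta\,\}$ is a normal subsemigroup that does not contain $e$. Every lattice in a simple Lie group of real rank one with finite center has such a quasimorphism \cite{Fujiwara}.
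\item The positive powers of a central element of infinite order form a normal subsemigroup that is not a subgroup. This applies to the inverse image of $\operatorname{Sp}(2n,\Z)$ in the universal cover of $\operatorname{Sp}(2n,\real)$. In higher rank, the center is the only source of examples (see~\ref{center}).
\end{enumerate}
\end{eg}

\begin{rem}
We compare Theorem~\ref{main} with earlier work.
\begin{enumerate}
\item Witte \cite{WitteProducts} proved the analogous statement for the ambient group $G$ (see~\ref{Witte}). We use his theorem in the last step of the proof. Some noncocompact cases of Theorem~\ref{main}, such as lattices of $\mathbb{Q}$-rank at least two, should be regarded as known (cf.~\cite{MorrisSurvey}). We know of no earlier proof that covers, for instance, the cocompact lattices in $\SL(3,\real)$.
\item M.~Burger and N.~Monod \cite{BM1,BM2} proved that $\Gamma$ has no nonzero homogeneous quasimorphism. By Example~\ref{examples}(\ref{eg-qm}), Theorem~\ref{main} implies this. However, an order need not come from a quasimorphism. For example, the group of compactly supported homeomorphisms of $\real$ is ordered pointwise, and is uniformly perfect. See \cite{BSH} for the relation between the two notions.
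\item For certain arithmetic groups of orthogonal type, N.~Avni and C.~Meiri \cite{AM} bound the number of conjugates of $\gamma$ and $\gamma^{-1}$ that are needed to express the elements of the normal closure of $\gamma$. Our method gives no such bounds.
\end{enumerate}
\end{rem}

The central idea comes from the study of actions on the circle by \'E.~Ghys \cite{Ghys}, in the group-theoretic form given to it by D.~Witte and R.~J.~Zimmer \cite[\S\S3--4]{WZ}. There, amenability provides an equivariant map on $G/P$, and this map is restricted to the orbits of rank-one subgroups $L$. In higher rank the centralizer of $L$ is not compact, so Moore's Ergodicity Theorem controls the restriction. Since these subgroups generate $G$, it controls the map itself.

We apply this idea to boundary values of harmonic functions. These are only distributions on $G/P$, but a Lipschitz condition allows them to be restricted to the orbits of $L$ (see~\ref{crucial}). The order is used twice. It produces a nonconstant Lipschitz harmonic function, up to a drift term (see~\ref{existence}). It also provides a positive linear functional, which prevents our averages from converging to zero (see~\ref{mass}).

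Several other ingredients are borrowed. The use of Lipschitz harmonic functions to study orders is modeled on \cite{DKNP} and \cite{DH}. Their construction needs an action on the line, which a partial order does not supply. We use instead a dominant element, as in \cite{EP}, and a rescaling in the manner of Zalcman's Lemma \cite{Zalcman}. The passage between $\Gamma$ and $G$ is a version of the discretization of Furstenberg \cite{FurstDiscrete} and Lyons--Sullivan \cite{LS}, carried out with Nummelin's splitting \cite{Nummelin}.

Section~\ref{prelims} collects the background on orders, Lie theory, lattices, harmonic functions, and random walks. Section~\ref{crucial-section} treats the restriction to rank-one subgroups. Section~\ref{proof-section} proves Theorem~\ref{main}, using a harmonic function that is constructed in Section~\ref{existence-section}. Section~\ref{versions} deals with reducible lattices, infinite center, and actions on ordered sets.

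\section{Preliminaries}\label{prelims}

Until Section~\ref{versions}, $G$ and $\Gamma$ are as in Theorem~\ref{main}. The letter $C$ denotes a constant whose value may change from line to line.

\subsection{Ordered groups}

\begin{lem}\label{equiv}
For any group $\Lambda$, the following are equivalent.
\begin{enumerate}
\item\label{e1} Every normal subsemigroup of $\Lambda$ is a subgroup.
\item\label{e2} For each $g\in\Lambda$, some nonempty product of conjugates of $g$ equals $e$.
\item\label{e3} Every bi-invariant partial order on $\Lambda$ is trivial.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{e1}$\Rightarrow$\ref{e2}) The nonempty products of conjugates of $g$ form a normal subsemigroup.

(\ref{e2}$\Rightarrow$\ref{e3}) If $g>e$, then every nonempty product of conjugates of $g$ is $>e$.

(\ref{e3}$\Rightarrow$\ref{e1}) Suppose the normal subsemigroup $S$ is not a subgroup. Then $S'=\{\,s\in S\mid s^{-1}\notin S\,\}$ is nonempty and conjugation invariant, and it does not contain $e$. It is closed under multiplication, because $s^{-1}=s'(ss')^{-1}$. So we obtain a nontrivial bi-invariant partial order by declaring that $x<y$ when $yx^{-1}\in S'$.
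\end{proof}

\begin{lem}\label{dominant}
Suppose $\Gamma$ has a nontrivial bi-invariant partial order. After replacing $\Gamma$ with a subgroup of finite index, we may assume that:
\begin{enumerate}
\item the normal subsemigroup $S=\{\,\gamma\mid\gamma\ge e\,\}$ generates $\Gamma$; and
\item there are a finite symmetric generating set $\Sigma$ of $\Gamma$ and an element $\zeta>e$, such that $\zeta^{-1}\le s\le\zeta$ for all $s\in\Sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $S$ is a normal subsemigroup, $SS^{-1}$ is a normal subgroup. It is infinite, because an element $>e$ has infinite order. By Theorem~\ref{NST}, we may assume $\Gamma=SS^{-1}$.

Lattices in $G$ are finitely generated, so we may choose $\Sigma$. Write each $s\in\Sigma$ as $p_sq_s^{-1}$ with $p_s,q_s\in S$. Let $\zeta$ be the product of all the $p_s$ and one element $>e$. Then $\zeta>e$ and $s\le p_s\le\zeta$. Applying this to $s^{-1}$ gives $\zeta^{-1}\le s$.
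\end{proof}

\begin{defn}\label{slope}
Assume the conclusions of Lemma~\ref{dominant}. A real function $\kappa$ on $\Gamma$ or on $G$ is \emph{increasing} if $\kappa(px)\ge\kappa(x)$ for all $p\in S$ and all $x$. The \emph{slope} of an increasing function $\kappa$ on $\Gamma$ is
\[u_\kappa(\gamma)=\kappa(\gamma\zeta)-\kappa(\gamma\zeta^{-1})\ge0.\]
\end{defn}

Left and right translates of increasing functions are increasing. For $s\in\Sigma$, both $\gamma$ and $\gamma s$ lie between $\gamma\zeta^{-1}$ and $\gamma\zeta$. Hence
\begin{equation}\label{slope-bound}
|\kappa(\gamma s)-\kappa(\gamma)|\le u_\kappa(\gamma).
\end{equation}

\subsection{Lie theory}

\begin{notation}\label{Lie}\leavevmode
\begin{itemize}
\item $G=KAN$ is an Iwasawa decomposition, $P\supset AN$ is the corresponding minimal parabolic subgroup, and $\overline N$ is opposite to $N$.
\item $|g|$ is the distance from $eK$ to $gK$ in the symmetric space $G/K$.
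\item For each simple real root $\alpha$, we fix $a_\alpha\in A$, such that $\alpha(\log a_\alpha)=0$ and $\beta(\log a_\alpha)>0$ for every other simple root $\beta$.
\item $L_\alpha$ is the centralizer of $a_\alpha$. It is a Levi subgroup of a parabolic subgroup $L_\alpha U_\alpha\supset P$. Here $U_\alpha\subset N$ is the unipotent radical, and $V_\alpha\subset\overline N$ is its opposite.
\item $H_\alpha=\langle a_\alpha\rangle V_\alpha$.
\end{itemize}
\end{notation}

The group $L_\alpha$ has semisimple real rank one. Because $\Rrank G\ge2$, we have $a_\alpha\ne e$, so the center of $L_\alpha$ is not compact. We will use the following standard facts.
\begin{itemize}
\item The subgroups $L_\alpha$ generate $G$.
\item Multiplication $V_\alpha\times L_\alpha\times U_\alpha\to G$ is a diffeomorphism onto a conull open set.
\item $a_\alpha^nva_\alpha^{-n}\to e$ as $n\to+\infty$, uniformly for $v$ in compact subsets of $V_\alpha$.
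\item $H_\alpha$ is a normal subgroup of $A\overline N$. (Indeed, $A\overline N\subset L_\alpha V_\alpha$.)
\end{itemize}

\begin{thm}[Witte \cite{WitteProducts}]\label{Witte}
In a connected, semisimple, real Lie group with finite center, every normal subsemigroup is a subgroup.
\end{thm}

\subsection{Lattices}

\begin{notation}\leavevmode
\begin{itemize}
\item $\ell$ is the word length on $\Gamma$ with respect to a finite symmetric generating set. When $\Gamma$ is ordered, we use the set $\Sigma$ of Lemma~\ref{dominant}.
\item Haar measure is normalized so that $\Gamma\backslash G$ has volume $1$. We write $L^2$ for the real Hilbert space $L^2(\Gamma\backslash G)$, and $L^2_0$ for the orthogonal complement of the constants. The group $G$ acts on both by $(\pi(g)\xi)(x)=\xi(xg)$.
\item $D\subset G$ is a compact set with nonempty interior whose translates $\gamma D$ are pairwise disjoint. The normalized Haar measure on $\gamma D$ is $\lambda_\gamma$.
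\item $m$ is a smooth, symmetric, compactly supported, bi-$K$-invariant probability density on $G$ that is positive on $D^{-1}D$. We put $\cM h(x)=\int_Gh(xy)\,m(y)\,dy$.
\end{itemize}
\end{notation}

\begin{thm}\label{lattice}\leavevmode
\begin{enumerate}
\item\label{LMR} {\upshape(Lubotzky--Mozes--Raghunathan \cite{LMR})} We have $\ell(\gamma)\le C(1+|\gamma|)$ for all $\gamma\in\Gamma$.
\item\label{gap} {\upshape(\cite{Bekka}, \cite{BC})} The representation $L^2_0$ has no almost invariant vectors. Hence the norm of $\cM$ on $L^2_0$ is less than $1$.
\item\label{Moore} {\upshape(Moore, \cite[Thm.~2.2.6]{ZimmerBook})} If $e\neq a\in A$, then $\pi(a)$ fixes no nonzero vector in $L^2_0$.
\end{enumerate}
\end{thm}

\subsection{Harmonic functions}

\begin{defn}
A continuous, right $K$-invariant function $h\colon G\to\real$ is \emph{harmonic with drift} $\delta\colon G\to\real$ if
\[\int_Kh(xky)\,dk=h(x)+\delta(y)\qquad\text{for all }x,y\in G.\]
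It is \emph{harmonic} if $\delta=0$. A map $f$ from $G$ to a Hilbert space is \emph{harmonic} if $\langle f,\xi\rangle$ is harmonic for every vector $\xi$.
\end{defn}

A harmonic function satisfies $\cM h=h$. For bounded functions there is a converse.

\begin{thm}[Furstenberg \cite{FurstPoisson}]\label{Furstenberg}
If $h$ is bounded and $\cM h=h$, then $h$ is harmonic.
\end{thm}

By a \emph{distribution} on $G/P$, we mean a continuous linear functional on the space of smooth signed measures on $G/P$. Thus, functions are distributions. Let $\nu$ be the $K$-invariant probability measure on $G/P$.

The harmonic functions are the joint eigenfunctions of the invariant differential operators on $G/K$ that have the same eigenvalues as the constants \cite[Ch.~IV, \S2]{Helgason}. The Poisson transform is a topological isomorphism from the distributions on $G/P$ onto the space of these eigenfunctions of at most exponential growth. We need the following part of this result.

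\begin{thm}[{Oshima--Sekiguchi \cite{OS}, van den Ban--Schlichtkrull \cite[\S12]{BS}}]\label{boundary}
If $h$ is harmonic and $\sup_g|h(g)|e^{-|g|}<\infty$, then there is a unique distribution $T_h$ on $G/P$, such that $h(g)=\langle T_h,g\nu\rangle$ for all $g\in G$. For each smooth signed measure $w$ on $G/P$, there is a constant $C_w$, independent of $h$, with
\[|\langle T_h,w\rangle|\le C_w\sup_g|h(g)|e^{-|g|}.\]
\end{thm}

By uniqueness, $h\mapsto T_h$ is linear, commutes with left translations, and sends constants to constants.

\subsection{Random walks}

Choose $\eta\in(0,1)$ so small that the measure $m(x^{-1}y)\,dy$ dominates $\eta\lambda_e$ for every $x\in D$. Define a sub-Markov kernel on $G$ by
\[\cQ(x,dy)=\begin{cases}m(x^{-1}y)\,dy-\eta\,\lambda_\gamma(dy)&\text{if }x\in\gamma D,\ \gamma\in\Gamma,\\ m(x^{-1}y)\,dy&\text{if }x\notin\Gamma D.\end{cases}\]
Consider the random walk $X_0=x,X_1,\dots$ with kernel $\cQ$. If $X_n\in\gamma D$, then the walk is killed with probability $\eta$. When this happens, we put $\tau=n+1$ and $\gamma_\tau=\gamma$. The construction commutes with left translation by $\Gamma$. Since $m$ has compact support, there is a constant $R$ with
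\begin{equation}\label{speed}
|x^{-1}\gamma_\tau|\le R\tau.
\end{equation}

\begin{lem}\label{tail}
For some $\epsilon>0$, the $\Gamma$-invariant function $x\mapsto\E_xe^{\epsilon\tau}$ is locally bounded and belongs to $L^2$.
\end{lem}

\begin{proof}
We claim that $\cQ$ has norm less than $1$ on $L^2$. If not, there are unit vectors $\xi_j\ge0$ with $\|\cQ\xi_j\|\to1$. Since $0\le\cQ\xi_j\le\cM\xi_j$, Theorem~\ref{lattice}(\ref{gap}) implies $\xi_j\to1$ in $L^2$. Then $\|\cQ1\|=1$. This is false, because $\cQ1=1-\eta$ on $\Gamma D$.

So $w=\sum_{n\ge0}e^{\epsilon n}\cQ^n1$ belongs to $L^2$ if $\epsilon$ is small. We have $w\le1+e^\epsilon\cM w$ at every point, so $w$ is locally bounded. The probability that $\tau>n$ is $\cQ^n1(x)$, so $\E_xe^{\epsilon\tau}\le e^\epsilon w(x)$.
\end{proof}

\begin{notation}\leavevmode
\begin{itemize}
\item $t(x)=\E_x\tau$ and $\bar t=\int t\,d\lambda_e$. Thus, $t\ge1$ and $t\in L^2$.
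\item $\mu$ is the law of $\gamma_\tau$ when $X_0$ has law $\lambda_e$.
\item $\epsilon_0>0$ is so small that $x\mapsto\E_xe^{\epsilon_0\ell(\gamma_\tau)}$ is locally bounded. It exists by \eqref{speed}, Lemma~\ref{tail}, and Theorem~\ref{lattice}(\ref{LMR}).
\end{itemize}
\end{notation}

\begin{defn}
A function $\kappa\colon\Gamma\to\real$ is \emph{balanced} if $|\kappa|\le Ce^{\epsilon_0\ell}$ for some $C$, and there is a number $d$, such that
\[\sum_{\gamma'\in\Gamma}\mu(\gamma')\,\kappa(\gamma\gamma')=\kappa(\gamma)+d\,\bar t\qquad\text{for all }\gamma\in\Gamma.\]
Its \emph{extension} is the function $\wt\kappa(x)=\E_x\kappa(\gamma_\tau)-d\,t(x)$ on $G$.
\end{defn}

The map $\kappa\mapsto\wt\kappa$ is linear, commutes with left translation by $\Gamma$, and sends constants to constants.

\begin{lem}\label{extension}
Let $\kappa$ be balanced.
\begin{enumerate}
\item\label{x-mean} We have $\int\wt\kappa\,d\lambda_\gamma=\kappa(\gamma)$ and $\cM\wt\kappa=\wt\kappa+d$. In particular, $\wt\kappa$ is continuous and right $K$-invariant.
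\item\label{x-deck} We have $\wt\kappa(\gamma x)-\wt\kappa(x)=\E_x[\kappa(\gamma\gamma_\tau)-\kappa(\gamma_\tau)]$. In particular, if $\kappa$ is increasing, then so is $\wt\kappa$.
\item\label{x-limit} Suppose balanced functions $\kappa_j$ satisfy a common bound $|\kappa_j|\le Ce^{\epsilon_0\ell}$, and converge pointwise. Then the limit is balanced, and the functions $\wt\kappa_j$ converge to its extension, pointwise and boundedly on compact sets.
\item\label{x-Lip} If $|\kappa(\gamma')-\kappa(\gamma)|\le\ell(\gamma^{-1}\gamma')$ for all $\gamma,\gamma'\in\Gamma$, then
\[|\wt\kappa(xy)-\wt\kappa(x)|\le C\bigl(|y|+t(x)+t(xy)\bigr),\]
where $C$ does not depend on $\kappa$.
\end{enumerate}
\end{lem}

\begin{proof}
(\ref{x-mean}) The first equation is the definition of $d$. For $x\in\gamma D$, conditioning on the first step gives
\[\wt\kappa(x)=\cQ\wt\kappa(x)+\eta\,\kappa(\gamma)-d=\cM\wt\kappa(x)-d.\]
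For $x\notin\Gamma D$ the computation is the same, without the term $\eta\,\kappa(\gamma)$.

(\ref{x-deck}) This follows from the equivariance of the walk.

(\ref{x-limit}) Apply the Dominated Convergence Theorem.

(\ref{x-Lip}) Run independent walks from $x$ and from $xy$, and let $(\tau,\gamma)$ and $(\tau',\gamma')$ be their outcomes. By \eqref{speed} and Theorem~\ref{lattice}(\ref{LMR}), we have $\ell(\gamma^{-1}\gamma')\le C(|y|+\tau+\tau')$. Take expectations, and note that $|d|\le\sum\mu(\gamma)\ell(\gamma)$.
\end{proof}

\section{A crucial lemma}\label{crucial-section}

In \cite[\S4]{WZ}, a measurable map on $G/P$ is restricted to almost every orbit of a rank-one subgroup. A distribution cannot be restricted in general. However, for the boundary value of a Lipschitz harmonic function, the element $a_\alpha$ makes this possible: it squeezes a test measure onto an orbit of $L_\alpha$, and the pairing with the distribution stays bounded.

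\begin{notation}\label{test}\leavevmode
\begin{itemize}
\item For a closed subgroup $J$ of $G$, let $\cD(J)$ be the space of smooth, compactly supported, signed measures on $J$. Let $\cD_0(J)$ consist of those of total mass $0$.
\item A \emph{test measure} is a compactly supported signed measure on $G$, of total mass $0$, whose image in $G/P$ is smooth. If $\theta\in\cD(V_\alpha)$ and $\psi\in\cD_0(L_\alpha)$, then $\theta*\psi$ is a test measure, because the map $V_\alpha\times L_\alpha\to G/P$ is a submersion.
\end{itemize}
\end{notation}

Suppose $f$ is a harmonic map from $G$ to a Hilbert space $\cH$, and
\begin{equation}\label{Lip}
\|f(xy)-f(x)\|\le B(1+|y|)\qquad\text{for all }x,y\in G.
\end{equation}
For a test measure $\varphi$ with image $\bar\varphi$ in $G/P$, define $f[\varphi]\in\cH$ by
\[\langle f[\varphi],\xi\rangle=\langle T_{\langle f,\xi\rangle},\bar\varphi\rangle\qquad\text{for }\xi\in\cH.\]
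Adding a constant vector to $f$ does not change $f[\varphi]$. Hence Theorem~\ref{boundary} gives
\begin{equation}\label{bounded}
\|f[g\varphi]\|\le C_\varphi\sup_y\|f(gy)-f(g)\|e^{-|y|}\le C_\varphi B\qquad\text{for all }g\in G.
\end{equation}

\begin{defn}
A simple root $\alpha$ is \emph{active} for $f$ if $f[\theta*\psi]\ne0$ for some $\theta\in\cD(V_\alpha)$ and $\psi\in\cD_0(L_\alpha)$.
\end{defn}

\begin{lem}\label{crucial}
Let
\begin{itemize}
\item $\cH$ be a separable real Hilbert space; and
\item $f\colon G\to\cH$ be a harmonic map that satisfies \eqref{Lip}.
\end{itemize}
Then:
\begin{enumerate}
\item\label{c-generate} If no simple root is active for $f$, then $f$ is constant.
\item\label{c-persist} If $\alpha$ is active for $f$, then there are a probability measure $\theta_1\in\cD(V_\alpha)$, a test measure $\varphi$, and a number $c>0$, such that
\[\int\|f[va_\alpha^n\varphi]\|\,d\theta_1(v)\ge c\qquad\text{for all large }n.\]
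\item\label{c-Moore} Suppose $\pi$ is an orthogonal representation of $H_\alpha$ on $\cH$, such that $\pi(a_\alpha)$ fixes no nonzero vector, and
\[f(by)-f(b)=\pi(b)f(y)\qquad\text{for all }b\in H_\alpha,\ y\in G.\]
Then $\alpha$ is not active for $f$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $\alpha$, and omit it from the notation. Fix a probability measure $\theta\in\cD(V)$, and let $\theta^{(n)}$ be its image under $v\mapsto a^nva^{-n}$. The supports of the measures $\theta^{(n)}$ shrink to $\{e\}$.

Let $\psi\in\cD_0(L)$, and put $\varphi=\theta*\psi$. Since $a$ centralizes $L$ and belongs to $P$,
\begin{equation}\label{squeeze}
a^n\varphi\text{ and }\theta^{(n)}*\psi\text{ have the same image in }G/P.
\end{equation}
For $\theta_1\in\cD(V)$, we have $\theta_1*\theta^{(n)}\to\theta_1$ in $\cD(V)$. Therefore
\begin{equation}\label{limit}
\int f[va^n\varphi]\,d\theta_1(v)=f[\theta_1*\theta^{(n)}*\psi]\longrightarrow f[\theta_1*\psi]\quad\text{weakly in }\cH.
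\end{equation}

(\ref{c-persist}) The probability measures span $\cD(V)$. So we may choose $\psi$ and a probability measure $\theta_1$ with $f[\theta_1*\psi]\ne0$. Now apply \eqref{limit}, with $c=\frac12\|f[\theta_1*\psi]\|$.

(\ref{c-Moore}) The hypothesis implies $f[b\varphi]=\pi(b)f[\varphi]$ for $b\in H$. So the left side of \eqref{limit} is $\pi(\theta_1)\pi(a)^nf[\varphi]$. By the Mean Ergodic Theorem, its Ces\`aro averages tend to $0$. Hence $f[\theta_1*\psi]=0$ for all $\theta_1$ and $\psi$.

(\ref{c-generate}) We may assume $\cH=\real$. Regard $T=T_f$ as a right $P$-invariant distribution on $G$. Define a distribution $T^\psi$ on $G$ by $\langle T^\psi,\chi\rangle=\langle T,\chi*\psi\rangle$ for $\chi\in\cD(G)$. By \eqref{squeeze},
\[\langle T^\psi,\chi\rangle=\lim_{n\to\infty}\langle T,\chi*\theta^{(n)}*\psi\rangle=\lim_{n\to\infty}\int f[ga^n\varphi]\,d\chi(g).\]
By \eqref{bounded}, the absolute value of this is at most $C_\varphi B$ times the total variation of $\chi$. Hence $T^\psi$ is a function in $L^\infty(G)$.

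Now take $\chi=\theta_1*\psi_1*\theta_2$, with $\theta_1\in\cD(V)$, $\psi_1\in\cD(L)$, and $\theta_2\in\cD(U)$. Since $L$ normalizes $U$, and $U\subset P$, the image of $\chi*\psi$ in $G/P$ is a scalar multiple of the image of $\theta_1*(\psi_1*\psi)$. We have $\psi_1*\psi\in\cD_0(L)$, and $\alpha$ is not active, so $\langle T^\psi,\chi\rangle=0$. Thus $T^\psi$ vanishes a.e.\ on $VLU$. This set is conull, so $T^\psi=0$.

For $l\in L$, let $\psi$ tend to the difference of the point masses at $l$ and $e$. We conclude that $T$ is right $L$-invariant. This holds for every $\alpha$, and the subgroups $L_\alpha$ generate $G$. So $T$ is constant, and therefore $f$ is constant.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof-section}

Suppose, for a contradiction, that $\Gamma$ has a nontrivial bi-invariant partial order (see~\ref{equiv}). We assume the conclusions of Lemma~\ref{dominant}. Theorem~\ref{existence} below provides an increasing, balanced function $\kappa_0$ on $\Gamma$, such that
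\begin{itemize}
\item $u_{\kappa_0}\le1$ and $u_{\kappa_0}(e)=1$; and
\item $\wt\kappa_0$ is harmonic with some drift $\delta$.
\end{itemize}

\begin{notation}
In this section, we identify functions on $\Gamma$ that differ by a constant, and we let $\Gamma$ act on them by $(\gamma\kappa)(x)=\kappa(\gamma^{-1}x)$.
\begin{itemize}
\item $\cB$ is the closed convex hull of $\Gamma\kappa_0$, for the topology of pointwise convergence.
\item $\cS$ is the set of measurable maps $\Phi\colon G\to\cB$, modulo null sets, such that $\Phi(\gamma g)=\gamma\Phi(g)$ for all $\gamma\in\Gamma$. We call these maps \emph{sections}.
\item $G$ acts on the right on $\cS$, by $\Phi^b(g)=\Phi(gb^{-1})$.
\item The \emph{mass} of a section is
\[\sigma(\Phi)=\int_Gu_{\Phi(g)}(e)\,\rho(g)\,dg,\]
where $\rho$ is a fixed, everywhere positive, probability density on $G$.
\end{itemize}
\end{notation}

Every $\kappa\in\cB$ is increasing and has $u_\kappa\le1$. So \eqref{slope-bound} gives $|\kappa(\gamma')-\kappa(\gamma)|\le\ell(\gamma^{-1}\gamma')$, and $\cB$ is compact and metrizable. By Lemma~\ref{extension}(\ref{x-limit}), every $\kappa\in\cB$ is balanced, and $\wt\kappa$ is harmonic with the \emph{same} drift $\delta$.

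Give $\cS$ the topology of weak$^*$ convergence in $L^\infty(G)$ of the functions $g\mapsto\Phi(g)(\gamma)-\Phi(g)(e)$, for $\gamma\in\Gamma$. Then $\cS$ is compact and convex, the action of $G$ is continuous and affine, and $\sigma$ is continuous and affine (cf.\ \cite[\S4.3]{ZimmerBook}). There are sections of positive mass. For example, put $\Phi=\gamma\kappa_0$ on $\gamma\mathcal F$, where $\mathcal F$ is a Borel fundamental domain for $\Gamma$.

For $\Phi\in\cS$ and $y\in G$, define
\[F_\Phi(y)(g)=\wt{\Phi(g)}(gy)-\wt{\Phi(g)}(g).\]
This is a $\Gamma$-invariant function of $g$. Because $t\in L^2$, Lemma~\ref{extension}(\ref{x-Lip}) shows that $F_\Phi(y)\in L^2$, and that $F_\Phi$ satisfies \eqref{Lip} with a constant $B$ that is independent of $\Phi$. Let
\[f_\Phi\colon G\to L^2_0\]
be the orthogonal projection of $F_\Phi$. The drift $\delta(y)$ does not depend on $g$, so the projection removes it. Thus $f_\Phi$ is harmonic. Directly from the definitions, we have $f_\Phi(e)=0$ and
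\begin{equation}\label{equivariance}
f_\Phi(by)-f_\Phi(b)=\pi(b)f_{\Phi^b}(y).
\end{equation}
Hence $f_\Phi[b\varphi]=\pi(b)f_{\Phi^b}[\varphi]$ for every test measure $\varphi$.

\begin{thm}\label{constant}
There is a section $\Phi$, such that $\sigma(\Phi)>0$ and $f_\Phi=0$.
\end{thm}

We first explain why this gives the desired contradiction.

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\Phi$ be as in Theorem~\ref{constant}. For each $y$, the function $F_\Phi(y)$ is essentially constant. Apply this to a countable dense set of points $y$. By continuity in $y$, there is a single continuous function $h$ on $G$, such that, for a.e.\ $g$, we have
\[\wt{\Phi(g)}(gy)-\wt{\Phi(g)}(g)=h(y)\qquad\text{for all }y\in G.\]
Since $\wt{\Phi(g)}$ is increasing, it follows that
\[h(g^{-1}pg\,y)\ge h(y)\qquad\text{for all }p\in S,\ y\in G.\]
This holds for a.e.\ $g$, and hence, by continuity, for every $g$.

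So the set of all $x\in G$ with $h(g^{-1}xg\,y)\ge h(y)$ for all $g$ and $y$ is a closed, normal subsemigroup of $G$ that contains $S$. By Theorem~\ref{Witte}, it is a subgroup. It therefore contains $\Gamma$, so it is all of $G$, by the Borel Density Theorem. Hence $h$ is constant.

Then $\Phi(g)$ is a constant function for a.e.\ $g$, by Lemma~\ref{extension}(\ref{x-mean}). This contradicts $\sigma(\Phi)>0$.
\end{proof}

To prove Theorem~\ref{constant}, we will average sections over the amenable groups $H_\alpha$. Slopes are nonnegative, so they cannot cancel in an average. The next lemma lets us take advantage of this.

\begin{lem}\label{mass}
For each test measure $\varphi$ and each $c>0$, there exists $c'>0$, such that every section $\Phi$ with $\|f_\Phi[\varphi]\|\ge c$ has $\sigma(\Phi)\ge c'$.
\end{lem}

\begin{proof}
Suppose $\sigma(\Phi_j)\to0$. It suffices to show that $\|f_{\Phi_j}[\varphi]\|\to0$ along a subsequence. Since slopes are nonnegative, we may pass to a subsequence and assume $u_{\Phi_j(g)}(e)\to0$ for a.e.\ $g$. By equivariance,
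\[u_{\Phi_j(g)}(\gamma)=u_{\Phi_j(\gamma^{-1}g)}(e)\to0\qquad\text{for all }\gamma\in\Gamma\text{ and a.e.\ }g.\]
So \eqref{slope-bound} shows that $\Phi_j(g)$ converges to the class of the constant functions.

Fix $y\in G$. By Lemma~\ref{extension}(\ref{x-limit}), we have $F_{\Phi_j}(y)\to0$ a.e. By Lemma~\ref{extension}(\ref{x-Lip}), the convergence is dominated by a function in $L^2$. Thus $\|f_{\Phi_j}(y)\|\to0$ for each $y$.

We also have $\|f_{\Phi_j}(y)\|\le B(1+|y|)$ and $f_{\Phi_j}=\cM f_{\Phi_j}$. Hence the convergence is uniform on compact sets, and $\sup_y\|f_{\Phi_j}(y)\|e^{-|y|}\to0$. Now apply \eqref{bounded}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{constant}]
For a section $\Phi$, let $I(\Phi)$ be the set of simple roots $\beta$, such that $H_\beta$ fixes $\Phi$. Among the sections of positive mass, choose $\Phi$ so that $I(\Phi)$ is maximal.

Suppose $f_\Phi\ne0$. Since $f_\Phi(e)=0$, the map $f_\Phi$ is not constant. So some simple root $\alpha$ is active for $f_\Phi$, by Lemma~\ref{crucial}(\ref{c-generate}). Write $a=a_\alpha$.

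\step{1}{We have $\alpha\notin I(\Phi)$.}
Otherwise, \eqref{equivariance} and Moore's Theorem~\ref{lattice}(\ref{Moore}) show that $f_\Phi$ satisfies the hypotheses of Lemma~\ref{crucial}(\ref{c-Moore}). Then $\alpha$ would not be active.

\step{2}{There is a probability measure $\theta_1\in\cD(V_\alpha)$, such that the masses of the sections
\[\Phi_n=\int\Phi^{va^n}\,d\theta_1(v)\]
are bounded away from $0$ for large $n$.}
Let $\theta_1$, $\varphi$, and $c$ be as in Lemma~\ref{crucial}(\ref{c-persist}). By \eqref{equivariance} and \eqref{bounded},
\[\|f_{\Phi^{va^n}}[\varphi]\|=\|f_\Phi[va^n\varphi]\|\le C_\varphi B.\]
For large $n$, the integral of this quantity over $v$ is at least $c$. So the quantity is at least $c/2$ on a set of $\theta_1$-measure at least $c/(2C_\varphi B)$. On that set, Lemma~\ref{mass} gives $\sigma(\Phi^{va^n})\ge c'$, where $c'>0$ does not depend on $v$ or $n$. Since $\sigma$ is affine and nonnegative, $\sigma(\Phi_n)\ge cc'/(2C_\varphi B)$.

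\step{3}{We obtain a contradiction.}
Let $\Psi\in\cS$ be a limit point of the averages $(\Phi_1+\dots+\Phi_j)/j$. By Step~2, we have $\sigma(\Psi)>0$. Since $\Phi_n^a=\Phi_{n+1}$, the section $\Psi$ is fixed by $a$.

For $v'\in V_\alpha$, we have
\[\Phi_n^{v'}=\int\Phi^{v\,(a^nv'a^{-n})\,a^n}\,d\theta_1(v).\]
Because $a^nv'a^{-n}\to e$, the right translate of $\theta_1$ by this element converges to $\theta_1$ in total variation. So $\Phi_n^{v'}-\Phi_n\to0$, and $\Psi$ is fixed by $v'$. Thus $\alpha\in I(\Psi)$.

Finally, let $\beta\in I(\Phi)$. Since $H_\beta$ is normal in $A\overline N$, the sections fixed by $H_\beta$ form a closed, convex, $A\overline N$-invariant set. This set contains $\Phi$, so it contains every $\Phi_n$, and hence $\Psi$. Therefore $I(\Psi)\supset I(\Phi)\cup\{\alpha\}$. By Step~1, this contradicts the maximality of $I(\Phi)$.
\end{proof}

\section{Increasing harmonic functions}\label{existence-section}

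It remains to construct the function $\kappa_0$. There are two ways for a function on $\Gamma$ to be Lipschitz, according to the side on which the generators act. Averaging on the right produces a harmonic function, but it preserves only the Lipschitz condition for multiplication on the left. Section~\ref{proof-section} needs the condition for multiplication on the right. We recover it by rescaling.

\begin{thm}\label{existence}
Let
\begin{itemize}
\item $\Gamma$ have a nontrivial bi-invariant partial order; and
\item $S$, $\Sigma$, and $\zeta$ be as in Lemma~\ref{dominant}.
\end{itemize}
Then there is an increasing, balanced function $\kappa_0\colon\Gamma\to\real$, such that
\begin{enumerate}
\item $u_{\kappa_0}(e)=1$, and $u_{\kappa_0}(\gamma)\le1$ for all $\gamma\in\Gamma$; and
\item $\wt\kappa_0$ is harmonic with some drift.
\end{enumerate}
\end{thm}

\begin{proof}
Let $\cZ$ be the set of increasing functions $\kappa$ on $\Gamma$, such that $\kappa(e)=0$ and $\kappa(\zeta\gamma)=\kappa(\gamma)+1$ for all $\gamma$. We have $\zeta^{-\ell(\gamma')}\le\gamma'\le\zeta^{\ell(\gamma')}$ for every $\gamma'\in\Gamma$. So each $\kappa\in\cZ$ satisfies
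\begin{equation}\label{leftLip}
|\kappa(\gamma'\gamma)-\kappa(\gamma)|\le\ell(\gamma')\qquad\text{for all }\gamma,\gamma'\in\Gamma.
\end{equation}
Hence $\cZ$ is convex, and is compact for the topology of pointwise convergence.

\step{1}{The set $\cZ$ contains a balanced function $\kappa$.}
The powers of $\zeta$ form a strictly increasing sequence, and each element of $\Gamma$ lies between two of them. So the function $\gamma\mapsto\min\{\,n\in\Z\mid\gamma\le\zeta^n\,\}$ is well defined. It belongs to $\cZ$, so $\cZ$ is nonempty.

Send each $\kappa\in\cZ$ to the function
\[\gamma\longmapsto\sum_{\gamma'}\mu(\gamma')\bigl(\kappa(\gamma\gamma')-\kappa(\gamma')\bigr).\]
This is an affine map from $\cZ$ to itself, and it is continuous by \eqref{leftLip}. So it has a fixed point $\kappa$. We have $|\kappa|\le\ell$, so $\kappa$ is balanced, with $d\,\bar t=\sum\mu(\gamma')\kappa(\gamma')$.

\step{2}{The extension $h=\wt\kappa$ is harmonic with some drift.}
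Fix $y\in G$, and put
\[E(x)=\int_Kh(xky)\,dk-h(x).\]
We must show that the continuous function $E$ is constant.

For $\gamma\in\Gamma$, the function $x\mapsto h(\gamma x)-h(x)$ is fixed by $\cM$. It is bounded, by \eqref{leftLip} and Lemma~\ref{extension}(\ref{x-deck}). So it is harmonic (see~\ref{Furstenberg}). This implies $E(\gamma x)=E(x)$.

Convolution of bi-$K$-invariant measures is commutative, and $\cM h=h+d$. Hence $\cM E=E$. By Theorem~\ref{lattice}(\ref{gap}), it now suffices to show $E\in L^2$.

From $|\kappa|\le\ell$, \eqref{speed}, and Theorem~\ref{lattice}(\ref{LMR}), we have $|h(x)|\le C(|x|+t(x))$. Also, \eqref{speed} shows that each coset in $\Gamma\backslash G$ has a representative $x$ with $|x|\le R\,t(x)$. For this representative,
\[|E(x)|\le C\Bigl(|y|+t(x)+\int_Kt(xky)\,dk\Bigr).\]
The right side belongs to $L^2$, as desired.

\step{3}{We rescale $\kappa$.}
We have $u_\kappa(e)=2$ and $u_\kappa(\gamma)\le2\ell(\gamma)+2\ell(\zeta)$. So, for $0<\epsilon\le\epsilon_0/2$, the function $u_\kappa\,e^{-\epsilon\ell}$ attains a positive maximum at some $\gamma_\epsilon\in\Gamma$. Define
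\[\kappa_\epsilon(\gamma)=\frac{\kappa(\gamma_\epsilon\gamma)-\kappa(\gamma_\epsilon)}{u_\kappa(\gamma_\epsilon)}.\]
This function is increasing and balanced, and its extension is harmonic with some drift. By the choice of $\gamma_\epsilon$, we have
\[u_{\kappa_\epsilon}(e)=1\qquad\text{and}\qquad u_{\kappa_\epsilon}(\gamma)=\frac{u_\kappa(\gamma_\epsilon\gamma)}{u_\kappa(\gamma_\epsilon)}\le e^{\epsilon\ell(\gamma)}.\]
Then \eqref{slope-bound} gives $|\kappa_\epsilon|\le\ell\,e^{\epsilon\ell}\le Ce^{\epsilon_0\ell}$, where $C$ is independent of $\epsilon$.

Let $\kappa_0$ be a pointwise limit of $\kappa_\epsilon$ along a sequence $\epsilon\to0$. It is increasing, with $u_{\kappa_0}(e)=1$ and $u_{\kappa_0}\le1$. By Lemma~\ref{extension}(\ref{x-limit}), it is balanced, and $\wt\kappa_\epsilon\to\wt\kappa_0$ boundedly on compact sets. So the expression $\int_K\wt\kappa_0(xky)\,dk-\wt\kappa_0(x)$ is a limit of expressions that do not depend on $x$. Thus $\wt\kappa_0$ is harmonic with some drift.
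\end{proof}

This completes the proof of Theorem~\ref{main}.

\section{Other versions of the main theorem}\label{versions}

If $G$ has no factor of real rank one, then irreducibility is not needed, and compact factors do no harm.

\begin{cor}
Let
\begin{itemize}
\item $G$ be a connected, semisimple, real Lie group with finite center and no simple factor of real rank one; and
\item $\Gamma$ be any lattice in $G$.
\end{itemize}
Then every normal subsemigroup of $\Gamma$ is a subgroup.
\end{cor}

\begin{proof}
Condition (\ref{e2}) of Lemma~\ref{equiv} holds for finite groups, and passes from a subgroup of finite index to the whole group. It also passes to extensions: first form a product of conjugates that lies in the normal subgroup, and then form a trivial product of conjugates of that element.

Dividing $G$ by its center and its compact factors changes $\Gamma$ only by a finite normal subgroup. The resulting lattice has a subgroup of finite index that is a direct product of irreducible lattices, each in a group of real rank at least two \cite[Ch.~V]{Raghunathan}. Theorem~\ref{main} applies to each of these.
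\end{proof}

When the center is infinite, it detects every normal subsemigroup that is not a subgroup.

\begin{cor}\label{center}
Let
\begin{itemize}
\item $G$ be a connected, semisimple, real Lie group with no compact factors, such that $\Rrank G\ge2$;
\item $Z$ be the center of $G$, which may be infinite;
\item $\Gamma$ be an irreducible lattice in $G$; and
\item $S$ be a normal subsemigroup of $\Gamma$.
\end{itemize}
Then $S\cap Z$ is nonempty, and $S$ is a subgroup if and only if $S\cap Z$ is a subgroup.
\end{cor}

\begin{proof}
The group $\Ad\Gamma$ is an irreducible lattice in $\Ad G$ \cite[Ch.~V]{Raghunathan}. So $\Ad S$ is a subgroup, by Theorem~\ref{main}. Thus, for each $p\in S$, there exists $q\in S$ with $pq\in S\cap Z$. If $S\cap Z$ is a subgroup, then $p^{-1}=q(pq)^{-1}\in S$. The converse is clear.
\end{proof}

Finally, Theorem~\ref{main} restricts every order-preserving action of $\Gamma$, with no assumption of dimension or regularity.

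\begin{cor}\label{posets}
Let $\Gamma$ be as in Theorem~\ref{main}.
\begin{enumerate}
\item\label{p1} Suppose $\Gamma$ acts by automorphisms on a partially ordered set $Y$. If $\gamma y\ge y$ for all $y\in Y$, then $\gamma$ acts trivially.
\item\label{p2} Suppose $\Lambda$ is a group with a bi-invariant partial order, and $\phi\colon\Gamma\to\Lambda$ is a homomorphism. Then no two distinct elements of $\phi(\Gamma)$ are comparable.
\end{enumerate}
\end{cor}

\begin{proof}
The sets $\{\,\gamma\mid\gamma y\ge y\text{ for all }y\,\}$ and $\{\,\gamma\mid\phi(\gamma)\ge e\,\}$ are normal subsemigroups of $\Gamma$. So they are closed under inversion, and the conclusions follow from antisymmetry.
\end{proof}

\begin{rem}
Part (\ref{p1}) applies to conformal actions that preserve the time orientation of a Lorentz manifold without closed causal curves. In such an action, no element sends every point into its own chronological future. Part (\ref{p2}) applies when $\Lambda$ is the universal cover of the identity component of the contactomorphism group of a closed contact manifold that is orderable in the sense of \cite{EP}.
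\end{rem}

\end{document}
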